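\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumerate}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
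\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}

\title[The Singer conjecture in convex projective geometry]{The Singer conjecture for convex projective orbifolds of finite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a discrete group acting with finite covolume on a properly convex domain of dimension $d$ has vanishing $L^2$-Betti numbers in every degree other than $d/2$. In particular, closed convex projective manifolds satisfy the Singer conjecture and the Hopf--Thurston conjecture on the sign of the Euler characteristic, and the same conclusions hold for projective reflection groups of finite covolume. The proof rests on a vanishing theorem for cohomology with coefficients in the exterior powers of the holonomy.
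\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

In this article, we show that the $L^2$-homology of a group of finite covolume in Hilbert geometry is concentrated in the middle dimension. Let $V$ be a real vector space of dimension $d+1\geq2$. A \emph{properly convex domain} is a non-empty open set $\Omega\subset\PP(V)$ that is convex and bounded in some affine chart. It carries a distance, the \emph{Hilbert metric}, and an associated measure. Both are preserved by the group $\Aut(\Omega)$ of projective symmetries of $\Omega$. The quotient of $\Omega$ by a discrete subgroup $\Gamma<\Aut(\Omega)$ is a \emph{convex projective orbifold}, and it is a manifold when $\Gamma$ is torsion-free. One says that $\Gamma$ \emph{divides} $\Omega$ if this quotient is compact, and that $\Gamma$ \emph{quasidivides} $\Omega$ if it has finite volume.

The model examples are lattices acting on real hyperbolic space or on the projectivization of another symmetric cone. Further examples come from reflection groups \cite{KV67,Vin71,Ben06a,Ben06b,Mar17,CLM20}, from bending \cite{JM87,Mar12,BM20}, and from branching or gluing \cite{Kap07,BDL18,BV25}. Fl\'echelles and Hwang \cite{FH26} recently completed the description of the reflection groups that quasidivide their Vinberg domain: they are those of the quasiperfect Coxeter polytopes of negative type. Many of these groups are not isomorphic to lattices in Lie groups, and a guiding question of the subject is which theorems about lattices remain true for them.

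One such theorem says that the $L^2$-Betti numbers $b_p^{(2)}$ of a lattice vanish unless $p$ is half the dimension of the symmetric space \cite{Dod79,Bor85,CG85}. The \emph{Singer conjecture} predicts the same for every closed aspherical manifold. It implies the \emph{Hopf--Thurston conjecture}, that $(-1)^m\chi(M)\geq0$ for such a manifold $M$ of dimension $2m$ (see \cite[Ch.~11]{Luc02}). Beyond the locally symmetric case, the Singer conjecture has been proved in dimension $3$ \cite{LL95}, for K\"ahler hyperbolic manifolds \cite{Gro91}, for right-angled Coxeter groups in dimension $4$ \cite{DO01}, and for many Gromov--Thurston branched covers \cite{AOS}. There are also vanishing results under pinched negative curvature \cite{DX84}. The sign of $\chi$ is known for nonpositively curved Riemannian $4$-manifolds \cite{Che55}.

These results do not cover convex projective manifolds of dimension at least $4$. The Hilbert metric is nonpositively curved only for ellipsoids \cite{KS58}, and no invariant Riemannian metric of nonpositive curvature is known on a general domain. The simplicial volume of convex projective manifolds was studied recently in \cite{Tam26}, but to our knowledge the sign of their Euler characteristic was unknown even in dimension $4$. We prove the following.

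\begin{thm}[see Theorem \ref{thm:main}]\label{thm:mainIntro}
Let $\Gamma$ quasidivide a properly convex domain $\Omega$ of dimension $d$. Then $b_p^{(2)}(\Gamma)=0$ for all $p\neq d/2$. If $d$ is even, then $b_{d/2}^{(2)}(\Gamma)\leq K\vol(\Omega/\Gamma)$, where $K$ depends only on $d$.
\end{thm}

We assume nothing about the regularity of $\partial\Omega$ or the ends of $\Omega/\Gamma$. The group may have torsion, and it is not assumed to be finitely generated.

\begin{cor}[see Corollaries \ref{cor:closed} and \ref{cor:euler}]\label{cor:HopfIntro}
Closed convex projective manifolds satisfy the Singer conjecture. If $M=\Omega/\Gamma$ is such a manifold and $d=2m$, then
\[
(-1)^m\chi(M)=\binom{2m+1}{m}^{-1}\dim H^m(M;\ext^mV)\geq0 .
\]
The inequality $(-1)^m\chi(M)\geq0$ also holds when $M$ has finite volume and the homotopy type of a finite complex.
\end{cor}

Theorem \ref{thm:mainIntro} applies to all the reflection groups of \cite{FH26}. It gives the sign of their Euler characteristic, and it shows that they virtually fiber algebraically when $d\geq3$ (see Corollary \ref{cor:coxeter}).

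Our proof does not study $L^2$-harmonic forms with trivial coefficients. Instead, we find a flat bundle whose cohomology is concentrated in the middle degree. For a flat bundle $E$ on a manifold $M$, let $H_!^p(M;E)$ be the image of $H_c^p(M;E)$ in $H^p(M;E)$.

\begin{thm}[see Theorem \ref{thm:vanishing}]\label{thm:vanishingIntro}
Let $M=\Omega/\Gamma$ be any convex projective manifold of dimension $d$, let $1\leq k\leq(d+1)/2$, and let $E$ be $\ext^kV$ or $\ext^kV^*$. Then $H_!^p(M;E)=0$ for $p<k$ and for $p>d-k$.
\end{thm}

For $k=\lceil d/2\rceil$, only the degree $d/2$ is left. Since the theorem holds in all covers, we can then remove the coefficients by an approximation argument.

\begin{rmk}
When $M$ is closed and $d$ is odd, Theorem \ref{thm:vanishingIntro} says that $\ext^{(d+1)/2}V$ is acyclic. When $M$ is closed and $d\geq3$, it gives $H^1(M;\ext^2V)=0$. For hyperbolic manifolds, $\ext^2V\cong\mathfrak{so}(d,1)$, and this is the Calabi--Weil rigidity theorem.
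\end{rmk}

Several ingredients come from earlier work. For closed hyperbolic manifolds, Theorem \ref{thm:vanishingIntro} belongs to the theory of Matsushima--Murakami and Borel--Wallach \cite{MM63,BW00}. Vanishing theorems on Hessian manifolds go back to Koszul \cite{Kos68}. Shima \cite{Shi86} carried the Kodaira--Nakano theorem over to compact Hessian manifolds, and Akagawa \cite{Aka19} gave $L^2$ versions. The inequality \eqref{eq:nakano} below is of Shima's type, and for $M$ closed and $2k<d+1$ the vanishing could be extracted from his theorem. Our contribution on this side is to identify the coefficients for which the vanishing ranges of $\Omega$ and of its dual leave only the middle degree, and to treat the case $2k=d+1$, where the curvature term is zero. The removal of the coefficients is due to Boschheidgen and Jaikin-Zapirain \cite{BJ22}, and we include a proof of the form that we need. The idea of cutting a manifold of finite volume along a shell of small volume is due to Cheeger and Gromov \cite{CG85}.

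\subsection*{Organization of the paper}
Sections \ref{sec:convex} and \ref{sec:L2} collect the background on convex domains and on $L^2$-Betti numbers. Section \ref{sec:lemmas} contains three independent lemmas. We prove Theorem \ref{thm:vanishingIntro} in Section \ref{sec:vanishing} and Theorem \ref{thm:mainIntro} in Section \ref{sec:main}. Section \ref{sec:euler} treats Euler characteristics and reflection groups, and ends with two conjectures.

\section{Convex projective geometry}\label{sec:convex}

Throughout, $N=d+1=\dim V$, and $\Omega\subset\PP(V)$ is a properly convex domain. We fix an open convex cone $C\subset V$ that projects onto $\Omega$, and we set
\[
\Aut(\Omega)=\{\gamma\in\GL(V)\mid\gamma C=C,\ |\det\gamma|=1\}.
\]
This group acts faithfully on $\Omega$.

\subsection{The Hilbert metric}
We write $d_\Omega$ for the Hilbert metric, $B(x,R)$ for its open balls, and $\mu_\Omega$ for the Busemann measure. The metric is proper and its balls are convex. A discrete subgroup $\Gamma<\Aut(\Omega)$ acts properly on $\Omega$, and it acts freely if it is torsion-free. If $Z\subset\Omega$ is a $\Gamma$-invariant Borel set, then $\vol(Z/\Gamma)$ is the measure of a Borel fundamental domain for $\Gamma$ in $Z$. Passing to a subgroup of index $n$ multiplies this number by $n$.

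The following is a consequence of Benz\'ecri's compactness theorem.

\begin{fact}[\cite{Bz60,CV06}]\label{fact:balls}
For every $R>0$ there are constants $0<v_R\leq v_R'$, depending only on $d$ and $R$, such that $v_R\leq\mu_\Omega(B(x,R))\leq v_R'$ for all $x\in\Omega$.
\end{fact}

\subsection{The characteristic function}
Let $C^*\subset V^*$ be the open cone of linear forms that are positive on $\overline C\smallsetminus\{0\}$. Its projectivization is the \emph{dual domain} $\Omega^*$, on which $\Aut(\Omega)$ acts by the dual representation. Fix a Lebesgue measure on $V^*$, and set
\[
\phi(x)=\log\int_{C^*}e^{-\eta(x)}\,d\eta\qquad(x\in C).
\]

\begin{fact}[\cite{Vin63}]\label{fact:char}
The function $\phi$ is smooth and $\Aut(\Omega)$-invariant, and $\phi(\lambda x)=\phi(x)-N\log\lambda$ for $\lambda>0$. Its Hessian $g=(\phi_{jk})$ is positive definite. The map $x\mapsto-d_x\phi$ is a diffeomorphism $C\to C^*$, and it induces an $\Aut(\Omega)$-equivariant diffeomorphism $\Omega\to\Omega^*$.
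\end{fact}

Thus $g$ is a Riemannian metric on $C$, invariant under $\Aut(\Omega)$ and under homotheties. Differentiating the homogeneity relation gives
\begin{equation}\label{eq:euler}
d_x\phi(x)=-N,\qquad g_x(x,x)=N .
\end{equation}

\subsection{Flat bundles}
A representation $E$ of a torsion-free discrete group $\Gamma<\Aut(\Omega)$ defines a flat bundle on $\Omega/\Gamma$, which we also denote by $E$. We compute its cohomology with $E$-valued differential forms. We will use Poincar\'e duality in the following form, which needs no finiteness assumption on the manifold.

\begin{fact}\label{fact:PD}
Let $E$ be a flat bundle on an oriented $n$-manifold. A closed $E$-valued $p$-form $\alpha$ is exact if and only if $\int\alpha\wedge\beta=0$ for every compactly supported closed $E^*$-valued $(n-p)$-form $\beta$.
\end{fact}

\section{\texorpdfstring{$L^2$}{L2}-Betti numbers}\label{sec:L2}

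Let $\Gamma$ be a countable group, $\cN\Gamma$ its von Neumann algebra, and $\dim_\Gamma$ L\"uck's dimension function on $\cN\Gamma$-modules. The $L^2$-Betti numbers of $\Gamma$ are
\[
b_p^{(2)}(\Gamma)=\dim_\Gamma H_p(\Gamma;\cN\Gamma).
\]
If $\Gamma$ is the fundamental group of a closed aspherical manifold, these are the $L^2$-Betti numbers of that manifold.

\begin{fact}[{\cite[Ch.~6]{Luc02}}]\label{fact:dim}
\leavevmode
\begin{enumerate}[(i)]
\item The function $\dim_\Gamma$ is additive in short exact sequences.
\item If $(A_s)$ is a directed system of modules of finite dimension, then its colimit has dimension $\sup_s\inf_{t\geq s}\dim_\Gamma\im(A_s\to A_t)$.
\item If $H<\Gamma$, then the functor $\cN\Gamma\otimes_{\cN H}-$ is exact and preserves dimensions.
\item If a subgroup $\Gamma'$ of finite index has a finite classifying space, then the number $\chi(\Gamma)\coloneqq\chi(\Gamma')/[\Gamma:\Gamma']$ equals $\sum_p(-1)^pb_p^{(2)}(\Gamma)$.
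\end{enumerate}
\end{fact}

Let $H$ be a finitely generated group, and let $B$ be a homomorphism between finitely generated free left $\Z H$-modules. We set $\rk^{(2)}(B)=\dim_H\im(\cN H\otimes_{\Z H}B)$. For a non-zero finite-dimensional real representation $E$ of $H$, and a normal subgroup $H'$ of finite index, we set
\[
\rk_{H'}(B;E)=\frac{\rank\Hom_{H'}(B,E)}{[H:H']\dim E}.
\]
The numerator is the rank of the real matrix obtained by letting the entries of $B$ act on $E\otimes\R[H/H']$.

\begin{fact}[\cite{Luc94}]\label{fact:luck}
If $(H_i)$ is a decreasing sequence of normal subgroups of finite index in $H$ with trivial intersection, then $\rk_{H_i}(B;\R)\to\rk^{(2)}(B)$.
\end{fact}

Recall also that a finitely generated subgroup of $\GL(V)$ is residually finite and virtually torsion-free, by the theorems of Malcev and Selberg.

\section{Lemmas}\label{sec:lemmas}

\subsection{Completeness}
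The next lemma is well known. We include a short proof.

\begin{lem}\label{lem:complete}
The metric $g$ on $C$ is complete.
\end{lem}

\begin{proof}
Fix $x\in C$, and let $\nu$ be the probability measure on $C^*$ proportional to $e^{-\eta(x)}d\eta$. Differentiation under the integral shows that $g_x(v,v)$ is the variance of $\eta\mapsto\eta(v)$ with respect to $\nu$.

Let $\xi\in C^*$ satisfy $\xi(x)=1$. The translate of $\nu$ by $\xi$ has density $f=e\cdot\mathbf 1_{C^*+\xi}$ with respect to $\nu$. This function has mean $1$ and variance $e-1$. Translation increases the mean of $\eta(v)$ by $\xi(v)$, so $\xi(v)$ is the covariance of $\eta(v)$ and $f$. By the Cauchy--Schwarz inequality, $\xi(v)^2\leq(e-1)g_x(v,v)$.

It follows that $\log\xi$ is $2$-Lipschitz on $(C,g)$ for every $\xi\in C^*$. Hence the ball of radius $R$ about $x$ lies in $(e^{-2R}x+\overline C)\cap(e^{2R}x-\overline C)$, which is a compact subset of $C$.
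\end{proof}

\subsection{Removing the coefficients}
The following is a version for finite covers of the main theorem of \cite{BJ22}, to which we owe the idea of reducing modulo large primes.

\begin{lem}\label{lem:twist}
Let $H$, $B$ and $E$ be as in Section \ref{sec:L2}, and let $\varepsilon>0$. There is a subgroup $H_0<H$ of finite index such that
\[
|\rk_{H'}(B;E)-\rk_{H'}(B;\R)|\leq\varepsilon
\]
for every normal subgroup $H'$ of finite index in $H$ that is contained in $H_0$.
\end{lem}

\begin{proof}
The representation is defined over a finitely generated field, which is a finite extension of a field of rational functions $\Q(t)=\Q(t_1,\dots,t_r)$. Restricting scalars to $\Q(t)$ multiplies the rank and the dimension by the same factor. We may therefore replace $E$ by a representation $\rho:H\to\GL_e(\Z[t][1/Q])$, where $Q\in\Z[t]$ is non-zero.

Choose $j$ such that $Q^j\rho(h)$ has polynomial entries for each of the finitely many $h$ that occur in $B$. Let $n=[H:H']$. Let $X$ be the matrix of $Q^jB$ acting on $\Z[t]^e\otimes\Z[H/H']$, and $X_0$ the matrix of $B$ acting on $\Z[H/H']$. There is a constant $A\geq2$, independent of $H'$, with the following properties. Both matrices have at most $An$ rows, their entries have degree at most $A$, and the absolute values of all the coefficients in any one row add up to at most $A$.

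Let $L\geq\max(1,2\deg Q)$ be an integer, and let $\mathcal S$ be the set of points of $\{1,\dots,L\}^r$ where $Q$ does not vanish. Then $|\mathcal S|\geq L^r/2$. Let $\ell$ be a prime that divides none of the integers $Q(a)$ for $a\in\mathcal S$. Evaluating $\rho$ at $a\in\mathcal S$ and reducing modulo $\ell$ gives a representation $\rho_a:H\to\GL_e(\F_\ell)$. We let $H_0$ be the intersection of the kernels of the $\rho_a$, and we assume that $H'\subset H_0$. We compare the ranks of $X$ and $X_0$ in three steps.

\begin{enumerate}[(i)]
\item Let $\Delta$ be a non-zero minor of $X$ of maximal size. Its degree is at most $A^2n$. If $\rank X(a)=\rank X-\delta$, then $\Delta$ vanishes to order at least $\delta$ at $a$. The orders of vanishing of $\Delta$ at the points of $\{1,\dots,L\}^r$ add up to at most $L^{r-1}\deg\Delta$, by the Schwartz--Zippel lemma with multiplicities \cite{DKSS13}. Hence some $a\in\mathcal S$ satisfies
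\[
0\leq\rank X-\rank X(a)\leq2A^2n/L .
\]

\item Every minor of the integer matrices $X(a)$ and $X_0$ has absolute value at most $(AL^A)^{An}$. If the rank of an integer matrix drops by $\delta$ modulo $\ell$, then $\ell^\delta$ divides its non-zero minors of maximal size. So for both matrices the drop is at most $An\log(AL^A)/\log\ell$.

\item Since $\rho_a$ factors through $H/H'$, the map $v\otimes h\mapsto\rho_a(h)^{-1}v\otimes h$ is an isomorphism from the $H$-module $\rho_a\otimes\F_\ell[H/H']$ to the sum of $e$ copies of $\F_\ell[H/H']$. So the rank of $X(a)$ modulo $\ell$ is $e$ times the rank of $X_0$ modulo $\ell$.
\end{enumerate}

Altogether,
\[
\frac{|\rank X-e\rank X_0|}{en}\leq\frac{2A^2}{L}+\frac{2A\log(AL^A)}{\log\ell}.
\]
This is at most $\varepsilon$ if we choose first $L$, and then $\ell$, large enough.
\end{proof}

\begin{cor}\label{cor:twist}
Let $H$ be finitely generated and residually finite, and let $f:\mathcal C_*\to\mathcal D_*$ be a chain map between complexes of finitely generated free $\Z H$-modules. Fix a degree $p$, a non-zero finite-dimensional real representation $E$, a subgroup $H_1$ of finite index, and $\varepsilon>0$. Then $H_1$ contains a normal subgroup $H'$ of finite index in $H$ such that
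\[
\Bigl|\dim_H\im H_p(\cN H\otimes f)-\frac{\rank H^p(\Hom_{H'}(f,E))}{[H:H']\dim E}\Bigr|\leq\varepsilon .
\]
\end{cor}

\begin{proof}
Let $B_1:\mathcal C_p\oplus\mathcal D_{p+1}\to\mathcal C_{p-1}\oplus\mathcal D_p$ be the map $(y,z)\mapsto(\partial y,fy+\partial z)$. Let $B_2:\mathcal C_p\to\mathcal C_{p-1}$ and $B_3:\mathcal D_{p+1}\to\mathcal D_p$ be the boundary maps. After tensoring with any right module, the image of $B_1$ is an extension of $\im B_2$ by $f(\ker B_2)+\im B_3$. The quotient of the latter by $\im B_3$ is the image of $H_p(f)$.

Therefore the first term in the statement equals $\rk^{(2)}(B_1)-\rk^{(2)}(B_2)-\rk^{(2)}(B_3)$. By linear duality, the second term is the same combination of the numbers $\rk_{H'}(B_i;E)$. Apply Lemma \ref{lem:twist} to each $B_i$. Then apply Fact \ref{fact:luck} to a sequence contained in $H_1$ and in the three resulting subgroups.
\end{proof}

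\subsection{Sets of small volume}

\begin{lem}\label{lem:cover}
There is a constant $K$, depending only on $d$, with the following property. Let $H'<\Aut(\Omega)$ be discrete and torsion-free. Let $A\subset\Omega/H'$ be relatively compact, and let $A^+$ be its open $1$-neighborhood. Suppose that every non-trivial element of $H'$ moves every point lying over $A^+$ by at least $4$. Then there is an open set $U$ with $A\subset U\subset A^+$ such that
\[
\dim H^p(U;E)\leq K\vol(A^+)\dim E
\]
for all $p$ and all flat bundles $E$.
\end{lem}

\begin{proof}
Choose a maximal set of points of $A$ with mutual distances at least $1$, and let $U$ be the union of the balls of radius $1$ around them. Then $A\subset U\subset A^+$. The balls of radius $1/2$ with the same centers are embedded and disjoint. By Fact \ref{fact:balls}, there are at most $\vol(A^+)/v_{1/2}$ centers, and each ball of radius $1$ meets at most $D=v'_{5/2}/v_{1/2}$ balls of the family. So the nerve of this cover of $U$ has at most $2^D\vol(A^+)/v_{1/2}$ simplices.

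By the hypothesis on displacements, each ball of radius $1$ is embedded, and a lift of it meets at most one lift of any other. Hence every non-empty intersection of these balls is homeomorphic to a convex open set. The \v Cech complex of the cover therefore computes $H^*(U;E)$, and the bound follows.
\end{proof}

\section{Cohomology of the exterior powers}\label{sec:vanishing}

This section is devoted to the following statement.

\begin{thm}\label{thm:vanishing}
Let $\Gamma<\Aut(\Omega)$ be discrete and torsion-free, and let $M=\Omega/\Gamma$. Let $1\leq k\leq N/2$, and let $E$ be $\ext^kV$ or $\ext^kV^*$. If $p<k$ or $p>d-k$, then every compactly supported closed $E$-valued $p$-form on $M$ is exact.
\end{thm}

A form that becomes exact in a finite cover is exact, by averaging. So we may assume that $\Gamma\subset\SL(V)$, and then $M$ is oriented. We fix the numbers
\[
q=N-k\geq N/2,\qquad c=1-\frac{2q}{N}\leq0 .
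\]

\subsection{Forms on the tube domain}
Let $\widehat M$ be the quotient of $C$ by the group generated by $\Gamma$ and by the homothety of ratio $2$. The map $x\mapsto([x],\phi(x))$ identifies $C$ with $\Omega\times\R$, and $\widehat M$ with $M\times S^1$. By Lemma \ref{lem:complete}, $g$ induces a complete metric on $\widehat M$.

Consider the tube domain $T=C+iV\subset V\otimes\C$, with linear coordinates $z^j=x^j+iy^j$. We regard $\phi$ as a function on $T$ that does not depend on $y$. Then
\[
\omega=i\partial\dbar\phi=\frac i4\sum_{j,l}\phi_{jl}\,dz^j\wedge d\bar z^l
\]
is a K\"ahler form, and its volume form is a constant multiple of $\det(\phi_{jl})\,dx\,dy$. The group $\Gamma$, the translations by $iV$, and the homotheties $h_\lambda(z)=\lambda z$ for $\lambda>0$ all act by holomorphic isometries.

We give the trivial holomorphic line bundle on $T$ the Hermitian metric $e^{-c\phi}$. Its curvature form is $c\,\omega$, and its Chern connection is $D'+\dbar$, where
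\[
D'=\partial-c\,\partial\phi\wedge{}.
\]
Let $D'^*$ and $\dbar^*$ be the formal adjoints for these metrics. On forms of total degree $s$, the Akizuki--Nakano identity \cite{AN54} (see \cite[Ch.~VII, \S1]{Dem}) is the equality of differential operators
\begin{equation}\label{eq:AN}
\dbar\dbar^*+\dbar^*\dbar=D'D'^*+D'^*D'+c\,(s-N).
\end{equation}

\begin{defn}
A smooth complex form $u$ on $T$, of any type, is \emph{admissible} if it is invariant under $\Gamma$ and under $iV$, if $h_2^*u=2^qu$, and if its support projects to a compact subset of $\widehat M$.
\end{defn}

The homothety $h_\lambda$ only multiplies the metric $e^{-c\phi}$ by a constant. So the operators $\dbar$, $D'$, $\dbar^*$ and $D'^*$ commute with $h_\lambda^*$. They also commute with $\Gamma$ and $iV$, so they preserve admissibility.

For admissible forms $u$ and $w$, consider the density on $C$ given by
\[
\delta(u,w)=\langle u,w\rangle_\omega\,e^{-c\phi}\det(\phi_{jl})\,|dx| .
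\]
It is $\Gamma$-invariant. Pulling back by $h_\lambda$ multiplies $e^{-c\phi}$ by $\lambda^{cN}$, and multiplies $\det(\phi_{jl})\,|dx|$ by $\lambda^{-N}$. Our choice of $c$ gives $cN-N=-2q$, so
\begin{equation}\label{eq:density}
h_\lambda^*\,\delta(u,w)=\delta(\lambda^{-q}h_\lambda^*u,\ \lambda^{-q}h_\lambda^*w).
\end{equation}
Taking $\lambda=2$ shows that $\delta(u,w)$ descends to $\widehat M$. We set $(u,w)=\int_{\widehat M}\delta(u,w)$ and $\|u\|^2=(u,u)$.

\begin{lem}\label{lem:adjoint}
For admissible $u$ and $w$, we have $(\dbar u,w)=(u,\dbar^*w)$ and $(D'u,w)=(u,D'^*w)$.
\end{lem}

\begin{proof}
Using a partition of unity on $\widehat M$, we may assume that $u$ is supported over an open subset of $\widehat M$ that lifts diffeomorphically to an open set $O\subset C$. Choose a lattice $\Lambda\subset V$. All the data are independent of $y$. So, up to one common constant, the four integrals are the usual Hermitian products on the K\"ahler manifold $(O+iV)/i\Lambda$. The form $u$ has compact support there, and the identities are the definition of the formal adjoints.
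\end{proof}

\subsection{The main estimate}

\begin{prop}\label{prop:estimate}
There is a constant $a$, depending only on $N$, such that
\[
\|u\|^2\leq8a^2\bigl(\|\dbar u\|^2+\|\dbar^*u\|^2\bigr)
\]
for every admissible form $u$ of type $(q,p)$ with $p+q<N$.
\end{prop}

\begin{proof}
Since $c\leq0$ and $p+q<N$, the last term of \eqref{eq:AN} is nonnegative. By Lemma \ref{lem:adjoint},
\begin{equation}\label{eq:nakano}
\|\dbar u\|^2+\|\dbar^*u\|^2\geq\|D'u\|^2+\|D'^*u\|^2 .
\end{equation}

We bound the right-hand side from below by using the radial direction of the cone. Let $\iota$ be contraction with the vector field $Z=\sum_jx^j\,\partial/\partial z^j$. This field is invariant under $\Gamma$, $iV$ and the homotheties, so $\iota$ preserves admissibility. By \eqref{eq:euler}, the length of $Z$ is a constant that depends only on $N$. So the pointwise operator norm of $\iota$ is bounded by such a constant $a$.

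Let $\mathcal E$ be the operator $\sum_jx^j\,\partial/\partial x^j$, acting on the coefficients of a form in the basis $d\bar z^I\wedge dz^J$. On forms that do not depend on $y$, we have $\partial=\frac12\sum_jdz^j\wedge\partial/\partial x^j$. On those of type $(q,p)$, it follows that
\[
\partial\iota+\iota\partial=\tfrac12(\mathcal E+q).
\]
Moreover, $\iota(\partial\phi)=-N/2$ by \eqref{eq:euler}. Hence
\begin{equation}\label{eq:cartan}
D'\iota+\iota D'=\tfrac12(\mathcal E+q+cN)=\tfrac12(\mathcal E+N-q).
\end{equation}

By \eqref{eq:density}, the operators $\lambda^{-q}h_\lambda^*$ preserve the norm of admissible forms. In type $(q,p)$, they send a coefficient $f(x)$ to $\lambda^pf(\lambda x)$. Differentiating at $\lambda=1$ gives $\re((\mathcal E+p)u,u)=0$. Together with \eqref{eq:cartan} and Lemma \ref{lem:adjoint}, this yields
\[
\tfrac12(N-q-p)\|u\|^2=\re\bigl[(\iota u,D'^*u)+(\iota D'u,u)\bigr]\leq a\|u\|\bigl(\|D'^*u\|+\|D'u\|\bigr).
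\]
Since $N-q-p\geq1$, we obtain $\|u\|^2\leq8a^2(\|D'u\|^2+\|D'^*u\|^2)$, and we conclude by \eqref{eq:nakano}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:vanishing}}
Let $F$ be the flat bundle on $\widehat M$ with fiber $\ext^qV^*\otimes\C$, on which $\Gamma$ acts naturally and the homothety acts trivially. It is the pullback of the bundle with the same fiber on $M$. We give it the Hermitian metric
\[
e^{-c\phi}\det(\phi_{jl})^{1/2}\,\ext^q(g^{-1}).
\]
This metric is well defined on $\widehat M$, because it is $\Gamma$-invariant and homogeneous of degree $cN-N+2q=0$. Let $d^*$ be the formal adjoint of $d$ on $F$-valued forms, for this metric and for $g$.

\begin{prop}\label{prop:hat}
If $p<k$, then every compactly supported closed $F$-valued $p$-form on $\widehat M$ is exact.
\end{prop}

\begin{proof}
Let $(e^j)$ be the basis of $V^*$ given by the coordinates. An $F$-valued form on $\widehat M$ lifts to an equivariant form $\alpha=\sum f_{IJ}(x)\,dx^I\otimes e^J$ on $C$, where $|J|=q$. We associate to it the form
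\[
u_\alpha=\sum f_{IJ}(x)\,d\bar z^I\wedge dz^J .
\]
Equivariance under $\Gamma$ means that $u_\alpha$ is $\Gamma$-invariant. The condition $h_2^*\alpha=\alpha$ means that $h_2^*u_\alpha=2^qu_\alpha$. So, for every $s$, we get a bijection from the compactly supported $F$-valued $s$-forms on $\widehat M$ to the admissible forms of type $(q,s)$.

We have $\dbar u_\alpha=\frac12u_{d\alpha}$. The volume density of $g$ is $\det(\phi_{jl})^{1/2}|dx|$, so $\|u_\alpha\|$ is the $L^2$-norm of $\alpha$, up to a positive factor that depends only on $N$, $q$ and $s$. In each degree, $\dbar^*$ therefore corresponds to a constant multiple of $d^*$. As $p+q<N$, Proposition \ref{prop:estimate} provides a constant $a'$ such that
\begin{equation}\label{eq:gap}
\|\alpha\|^2\leq a'\bigl(\|d\alpha\|^2+\|d^*\alpha\|^2\bigr)
\end{equation}
for all compactly supported $F$-valued $p$-forms $\alpha$.

Let $\mathcal A_c^s$ be the space of smooth compactly supported $F$-valued $s$-forms. The Hilbert space of square-integrable $p$-forms is the orthogonal sum
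\[
\mathcal H\oplus\overline{d\mathcal A_c^{p-1}}\oplus\overline{d^*\mathcal A_c^{p+1}},
\]
where $\mathcal H$ consists of the forms $\theta$ with $d\theta=d^*\theta=0$. These forms are smooth, by elliptic regularity. Since $\widehat M$ is complete, there are smooth compactly supported functions $\chi_j:\widehat M\to[0,1]$ that tend pointwise to $1$ and satisfy $|d\chi_j|\leq1/j$. For $\theta\in\mathcal H$, applying \eqref{eq:gap} to $\chi_j\theta$ gives $\|\chi_j\theta\|^2\leq2a'\|\theta\|^2/j^2$. Hence $\mathcal H=0$.

A closed form $\alpha\in\mathcal A_c^p$ is orthogonal to $d^*\mathcal A_c^{p+1}$, so it is an $L^2$-limit of exact forms. By Stokes' theorem, $\int\alpha\wedge\beta=0$ for every compactly supported closed $F^*$-valued form $\beta$ of complementary degree. Thus $\alpha$ is exact, by Fact \ref{fact:PD}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
Suppose first that $p<k$ and $E=\ext^kV$. Since $\Gamma\subset\SL(V)$, we have $E\cong\ext^qV^*$. A compactly supported closed $E$-valued $p$-form $\alpha$ on $M$ pulls back to a compactly supported closed form on $\widehat M=M\times S^1$. This pullback is exact by Proposition \ref{prop:hat}. Restricting a primitive to a slice $M\times\{*\}$, and taking its real part, shows that $\alpha$ is exact.

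The same argument applies to the action of $\Gamma$ on $\Omega^*\subset\PP(V^*)$. By Fact \ref{fact:char}, $\Omega^*$ is equivariantly diffeomorphic to $\Omega$. This settles the case where $p<k$ and $E=\ext^kV^*$.

Finally, suppose that $p>d-k$, and let $\alpha$ be a compactly supported closed $E$-valued $p$-form. Since $d-p<k$, every compactly supported closed $E^*$-valued $(d-p)$-form $\beta$ is exact, by the two previous cases. As $\alpha$ is closed and has compact support, $\int\alpha\wedge\beta=0$. So $\alpha$ is exact, by Fact \ref{fact:PD}.
\end{proof}

\section{Groups of finite covolume}\label{sec:main}

We now come to the main theorem. Let $K$ be the constant of Lemma \ref{lem:cover}.

\begin{thm}\label{thm:main}
Let $\Gamma<\Aut(\Omega)$ be a discrete subgroup with $\vol(\Omega/\Gamma)<\infty$. Then $b_p^{(2)}(\Gamma)\leq K\vol(\Omega/\Gamma)$ for all $p$, and $b_p^{(2)}(\Gamma)=0$ for $p\neq d/2$.
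\end{thm}

\subsection{Neighborhoods of an orbit}
Fix a point $o\in\Omega$. For $s>0$, let $\mathcal C_p(s)$ be the free abelian group on the tuples $(\gamma_0,\dots,\gamma_p)\in\Gamma^{p+1}$ such that the balls $B(\gamma_io,s)$ have a common point. With the usual boundary map, $\mathcal C_*(s)$ is a complex of free $\Z\Gamma$-modules. These modules are finitely generated, because the action is proper. The union of the $\mathcal C_*(s)$ is the standard free resolution of $\Z$. For $s\leq t$, set
\[
\beta_p(s,t)=\dim_\Gamma\im\bigl(H_p(\cN\Gamma\otimes_{\Z\Gamma}\mathcal C_*(s))\to H_p(\cN\Gamma\otimes_{\Z\Gamma}\mathcal C_*(t))\bigr).
\]
Homology commutes with directed colimits, so Fact \ref{fact:dim}(ii) gives
\begin{equation}\label{eq:colimit}
b_p^{(2)}(\Gamma)=\sup_s\,\inf_{t\geq s}\,\beta_p(s,t).
\end{equation}

Now fix $t$, and let $H$ be the subgroup generated by the finite set of all $\gamma\in\Gamma$ with $d_\Omega(o,\gamma o)<2t$. For $s\leq t$, the complex $\mathcal C_*(s)$ is induced from the complex of $\Z H$-modules $\mathcal C^H_*(s)$ spanned by the tuples in $H$. By Fact \ref{fact:dim}(iii), we may compute $\beta_p(s,t)$ with $H$ and $\mathcal C_*^H$ in place of $\Gamma$ and $\mathcal C_*$.

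Let $r(x)=d_\Omega(x,Ho)$, and let $Y_s=\{r<s\}$. By the definition of $H$, we have $\gamma Y_t\cap Y_t=\varnothing$ for $\gamma\in\Gamma\smallsetminus H$. So $Y_t/H$ embeds in $\Omega/\Gamma$, and $r=d_\Omega(\cdot,\Gamma o)$ on $Y_t$.

\begin{lem}\label{lem:nerve}
Let $H'<H$ be torsion-free of finite index, and let $E$ be a finite-dimensional representation of $H$. For $s\leq t$, the complex $\Hom_{H'}(\mathcal C_*^H(s),E)$ computes $H^*(Y_s/H';E)$, compatibly with the restriction maps in $s$.
\end{lem}

\begin{proof}
Consider the $H'$-invariant part of the \v Cech--de Rham double complex, with coefficients in $E$, of the locally finite cover $(B(ho,s))_{h\in H}$ of $Y_s$. It is exact in positive \v Cech degrees, because this cover admits an $H'$-equivariant partition of unity. It is exact in positive de Rham degrees, because the intersections of balls are convex and $H'$ permutes the tuples freely. Its two edge complexes are the de Rham complex of $Y_s/H'$ and $\Hom_{H'}(\mathcal C_*^H(s),E)$. The construction is natural in $s$.
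\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $\tau(t)$ be the volume of the image in $\Omega/\Gamma$ of the set $\{x\mid d_\Omega(x,\Gamma o)>t-4\}$.

\begin{prop}\label{prop:shell}
Suppose that $0<s\leq t-3$. Then $\beta_p(s,t)\leq K\vol(\Omega/\Gamma)$ for all $p$, and $\beta_p(s,t)\leq K\tau(t)$ for $p\neq d/2$.
\end{prop}

\begin{proof}
Let $k=\lceil d/2\rceil$ and $E=\ext^kV$. Then $1\leq k\leq N/2$, and every $p\neq d/2$ satisfies $p<k$ or $p>d-k$.

An element of $H$ that moves some point of $Y_t$ by less than $4$ is conjugate in $H$ to an element of the finite set $\{h\mid d_\Omega(o,ho)<2t+4\}$. By the theorems of Malcev and Selberg, $H$ therefore has a torsion-free normal subgroup $H_1$ of finite index whose non-trivial elements move every point of $Y_t$ by at least $4$.

Let $\varepsilon>0$. By Corollary \ref{cor:twist} and Lemma \ref{lem:nerve}, there is a subgroup $H'\subset H_1$, of finite index $n$ in $H$, such that
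\begin{equation}\label{eq:approx}
\beta_p(s,t)\leq\varepsilon+\frac{\rank\bigl(H^p(Y_t/H';E)\to H^p(Y_s/H';E)\bigr)}{n\dim E}.
\end{equation}
We work in the manifold $M'=\Omega/H'$, on which $r$ is a proper $1$-Lipschitz function.

Apply Lemma \ref{lem:cover} to $A=Y_s/H'$. Here $A^+\subset Y_t/H'$, so $\vol(A^+)\leq n\vol(\Omega/\Gamma)$. The restriction map in \eqref{eq:approx} factors through $H^p(U;E)$, and hence $\beta_p(s,t)\leq\varepsilon+K\vol(\Omega/\Gamma)$. This proves the first bound.

Now let $p\neq d/2$, and take for $A$ the shell $\{t-3<r<t-2\}\subset M'$. Then $A^+\subset\{t-4<r<t\}$, so $\vol(A^+)\leq n\tau(t)$. By Lemma \ref{lem:cover},
\begin{equation}\label{eq:shell}
\rank\bigl(H^p(Y_t/H';E)\to H^p(A;E)\bigr)\leq Kn\tau(t)\dim E .
\end{equation}

We claim that a class on $Y_t/H'$ that vanishes on $A$ also vanishes on $Y_s/H'$. Represent it by a closed form $\alpha$, and write $\alpha=d\eta$ on $A$. Choose a smooth function $\psi$ on $M'$ that equals $1$ near $\{r\leq t-3\}$ and $0$ near $\{r\geq t-2\}$. The form
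\[
\alpha'=\psi\alpha+d\psi\wedge\eta
\]
extends by zero to a smooth compactly supported form on $M'$. It is closed, since $d\alpha'=d\psi\wedge(\alpha-d\eta)=0$. By Theorem \ref{thm:vanishing}, it is exact. As $\alpha'=\alpha$ on $Y_s/H'$, the claim follows.

By the claim, the rank in \eqref{eq:approx} is at most the rank in \eqref{eq:shell}. Hence $\beta_p(s,t)\leq\varepsilon+K\tau(t)$, and $\varepsilon$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $\Omega/\Gamma$ has finite volume, $\tau(t)\to0$ as $t\to\infty$. The theorem now follows from \eqref{eq:colimit} and Proposition \ref{prop:shell}.
\end{proof}

\section{The Euler characteristic}\label{sec:euler}

For closed manifolds, the sign of the Euler characteristic already follows from Theorem \ref{thm:vanishing}, without any $L^2$-Betti numbers.

\begin{cor}\label{cor:closed}
Let $M=\Omega/\Gamma$ be a closed convex projective manifold. If $d=2m$, then
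\[
\dim H^m(M;\ext^mV)=(-1)^m\binom{2m+1}{m}\chi(M).
\]
If $d=2m-1$, then $H^p(M;\ext^mV)=0$ for all $p$.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:vanishing} with $k=m$. For $d=2m-1$, it covers all degrees. For $d=2m$, it covers all degrees except $m$, and $\sum_p(-1)^p\dim H^p(M;E)=\chi(M)\dim E$ for every flat bundle $E$.
\end{proof}

Theorem \ref{thm:main} and Fact \ref{fact:dim}(iv) extend the inequality to finite volume, and complete the proof of Corollary \ref{cor:HopfIntro}.

\begin{cor}\label{cor:euler}
Suppose that $\Gamma$ quasidivides $\Omega$, and that a subgroup of finite index in $\Gamma$ has a finite classifying space. If $d$ is odd, then $\chi(\Gamma)=0$. If $d=2m$, then
\[
0\leq(-1)^m\chi(\Gamma)=b_m^{(2)}(\Gamma)\leq K\vol(\Omega/\Gamma).
\]
\end{cor}

We turn to reflection groups, with the terminology of \cite{FH26}. Let $P\subset\PP(V)$ be a Coxeter polytope of negative type, with set of facets $S$ and Coxeter group $W_P$. By \cite{Vin71}, $W_P$ acts faithfully and discretely on the Vinberg domain $\Omega_P$, which is properly convex. By \cite[Thm.~1.1]{FH26}, which extends \cite{Mar17}, this action has finite covolume exactly when $P$ is \emph{quasiperfect}, that is, when each of its vertices is elliptic or parabolic.

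\begin{cor}\label{cor:coxeter}
Let $P$ be a quasiperfect Coxeter polytope of negative type and of dimension $d$.
\begin{enumerate}[(i)]
\item We have $b_p^{(2)}(W_P)=0$ for $p\neq d/2$.
\item The sum $\sum_J(-1)^{|J|}/|W_J|$, over the subsets $J\subset S$ that generate a finite group $W_J$, is zero if $d$ is odd. If $d$ is even, its product with $(-1)^{d/2}$ is nonnegative.
\item If $d\geq3$, then a subgroup of finite index in $W_P$ maps onto $\Z$ with finitely generated kernel. For any $j<d/2$, and for any $j$ if $d$ is odd, there is such a map whose kernel has type $\mathrm{FP}_j(\Q)$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (i) is a case of Theorem \ref{thm:main}. A finitely generated Coxeter group virtually has a finite classifying space, and the sum in (ii) is its Euler characteristic \cite{Dav08}. So (ii) follows from Corollary \ref{cor:euler}.

Finitely generated Coxeter groups are virtually RFRS \cite{HW10,Ago08}. Let $j\geq1$. By \cite{Kie20,Fis24}, a virtually RFRS group of type $\mathrm{FP}_j(\Q)$ whose $L^2$-Betti numbers vanish in degrees $0,\dots,j$ virtually maps onto $\Z$ with kernel of type $\mathrm{FP}_j(\Q)$. Such a kernel is finitely generated, so (iii) follows from (i).
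\end{proof}

The inequality $(-1)^m\chi\geq0$ is not always strict. Equality holds for tori covered by a simplex, and for the compact quotients of the $8$-dimensional domain $\SL(3,\C)/\mathrm{SU}(3)$. Hopf's conjecture for negatively curved manifolds predicts a strict inequality, and our arguments do not give its projective analogue.

\begin{conj}
If $\Gamma$ quasidivides a strictly convex domain of dimension $2m$, then $b_m^{(2)}(\Gamma)>0$.
\end{conj}

For a closed manifold $M$, Corollary \ref{cor:closed} reduces this to finding one non-zero class in $H^m(M';\ext^mV)$ for one finite cover $M'$ of $M$. For reflection groups, we expect that strict convexity is not needed.

\begin{conj}
If $P$ is a quasiperfect Coxeter polytope of negative type and even dimension, and $W_P$ is not virtually abelian, then $\chi(W_P)\neq0$.
\end{conj}

\end{document}
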